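\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[text={5.8in,8.4in},centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\p{\partial}
\def\e{\varepsilon}
\def\CC{\mathcal C}
\def\RR{\mathcal R}
\def\EE{\mathcal E}
\def\NN{\mathcal N}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\pair}[1]{\left\langle #1\right\rangle}

\title[Dirichlet-to-Neumann maps and isotropic cloaking]{The range of the Dirichlet-to-Neumann map and perfect isotropic cloaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Dirichlet-to-Neumann maps of scalar conductivities on a ball in $\R^n$, $n\geq3$, that equal one near the boundary and satisfy $\gamma\in L^p$, $\gamma^{-1}\in L^q$, where $1<p,q<\infty$ and $1/p+1/q>2/(n-1)$. The only constraints are symmetry, conservation of current, the maximum principle and analyticity. In particular, these conductivities reproduce exactly the boundary measurements of every Riemannian manifold with the same Euclidean collar, and they include perfect isotropic cloaks. The condition on the exponents is sharp. When it fails, the characterization is false and there is no perfect isotropic cloak. This rules out perfect cloaking by isotropic materials of bounded contrast, however rough.
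\end{abstract}

\maketitle

\section{Introduction}

Calder\'on's problem \cite{Cal} asks what can be learned about a conductor from voltages and currents on its surface. Let $\Omega$ be the unit ball in $\R^n$, $n\geq3$. We write $S=\p\Omega$, and $B_R$ for the concentric ball of radius $R$. For $1\leq p,q\leq\infty$, let $\CC_{p,q}$ be the set of measurable functions $\gamma:\Omega\to(0,\infty)$ such that
$$\gamma\in L^p(\Omega),\qquad \gamma^{-1}\in L^q(\Omega),\qquad \gamma=1\text{ near }S.$$
The Dirichlet-to-Neumann map of $\gamma$ is the symmetric operator with quadratic form
\begin{equation}\label{DN}
\Lambda_\gamma(f)=\inf\Big\{\int_\Omega\gamma|\nabla u|^2\,dx:\ u\in W^{1,1}(\Omega),\ u|_S=f\Big\},\qquad f\in H^{1/2}(S).
\end{equation}
We use the same symbol for an operator and its form. Since $\gamma^{-1}\in L^1$, there is a unique minimizer $u_f$. It solves $\nabla\cdot\gamma\nabla u_f=0$, and truncation shows that it obeys the maximum principle. For a compact Riemannian manifold $(M,g)$ with boundary, $\Lambda_g$ is defined in the same way by the Dirichlet integral of $g$. If $e$ is the Euclidean metric, then $\Lambda_\gamma=\Lambda_{ce}$ with $c=\gamma^{2/(n-2)}$.

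Most of the literature concerns injectivity. Sylvester and Uhlmann \cite{SU} proved it for smooth $\gamma$, and the case of smooth metrics, up to isometry, has recently been announced in \cite{OA1}. Uniqueness also holds if $\log\gamma\in W^{1,n}$ \cite{CJLT}, while two different bounded, uniformly positive conductivities with the same data are constructed in \cite{OA2}. None of these results is used below. Much less is known about the image of the forward map.
\begin{itemize}
\item[(Q1)] Which operators on $S$ are Dirichlet-to-Neumann maps?
\end{itemize}
For planar resistor networks, (Q1) is answered by sign conditions on minors \cite{CdV,CIM}. Planar conductivities satisfy analogous conditions \cite{IM}, and there is a complex analytic characterization for Riemann surfaces \cite{HM}. In dimension three, Camar-Eddine and Seppecher \cite{CS} identified the closure of the isotropic energies under Mosco convergence with a class of Dirichlet forms. This describes the limits of data, but does not say which limits are attained. On a general manifold, C\^arstea, Feizmohammadi and Oksanen \cite{CFO} proved a strict concavity inequality for the Dirichlet-to-Neumann maps of small potentials.

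The paper \cite{CFO} also contains a rigidity theorem: on a transversally anisotropic manifold with nontrapping transversal factor, $\Lambda_{cg}=\Lambda_g$ forces a smooth conformal factor $c$ to equal one. The opposite of rigidity is cloaking. We call $\gamma$ a \emph{perfect cloak} for $B_R$ if $\Lambda_{\tilde\gamma}=\Lambda_1$ for every $\tilde\gamma$ that equals $\gamma$ outside $B_R$ and is bounded and uniformly positive in $B_R$.
\begin{itemize}
\item[(Q2)] Can a scalar conductivity, that is, a conformal factor, be a perfect cloak?
\end{itemize}
The perfect cloaks of Greenleaf, Lassas and Uhlmann \cite{GLU} come from singular changes of variables and have unbounded anisotropy. The isotropic constructions known to us, such as \cite{GKLU,AKLL}, are approximate. The degeneracy needed for anisotropic cloaking in the plane is studied in \cite{ALP}.

\subsection{Main results}
We write $L=\Lambda_1$. This operator multiplies spherical harmonics of degree $l$ by $l$, and Douglas' formula reads
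$$L(f)=\frac12\iint_{S\times S}J_0(x,y)\,(f(x)-f(y))^2,\qquad J_0(x,y)=\frac{2}{|S|\,|x-y|^{n}}.$$
Let $\RR$ be the set of operators $L+K$, where $K$ has a real valued, symmetric, real-analytic kernel on $S\times S$ such that
$$K1=0,\qquad K(x,y)<J_0(x,y)\quad\text{for }x\neq y.$$
Analyticity reflects the homogeneous layer near $S$, and the inequality is the maximum principle. Our first theorem says that there are no other constraints.

\begin{theorem}\label{thm_range}
Let $n\geq3$, $1\leq p<\infty$, $1\leq q\leq\infty$, and suppose that
\begin{equation}\label{super}
\frac1p+\frac1q>\frac{2}{n-1}.
\end{equation}
Then
$$\{\Lambda_\gamma:\gamma\in\CC_{p,q}\}=\RR.$$
Moreover, given $\Lambda\in\RR$ and $0<R<1$, one can choose $\gamma\in\CC_{p,q}$ with $\Lambda_\gamma=\Lambda$ so that every $u_f$ is constant on $B_R$. The map $\Lambda_\gamma$ is then unchanged if $\gamma$ is replaced on $B_R$ by any bounded, uniformly positive conductivity.
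\end{theorem}

In particular, the range is a convex set. For the conductivities that we construct and smooth $f$, the infimum in \eqref{DN} is the same over smooth functions $u$, so the result does not rest on a Lavrentiev gap. One consequence is that anisotropy and topology can both be imitated exactly.

\begin{corollary}\label{cor_manifold}
Let $p,q$ be as in Theorem \ref{thm_range}. Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq3$ in which a neighborhood of $\p M$ is isometric to a neighborhood of $S$ in $\overline\Omega$. Then $\Lambda_g=\Lambda_\gamma$ for some $\gamma\in\CC_{p,q}$.
\end{corollary}

Both parts of Theorem \ref{thm_range} fail on the other side of \eqref{super}, including the critical line.

\begin{theorem}\label{thm_sharp}
Let $n\geq3$, $1<p,q<\infty$ and $1/p+1/q\leq2/(n-1)$.
\begin{itemize}
\item[(i)] Suppose that $\gamma\in\CC_{p,q}$ and $\Lambda_\gamma=\Lambda_1$. If $Z\subset\Omega$ is measurable and $\nabla u_f=0$ almost everywhere on $Z$ for every $f\in C^\infty(S)$, then $|Z|=0$.
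\item[(ii)] There is an element of $\RR$ that is not of the form $\Lambda_\gamma$ with $\gamma\in\CC_{p,q}$.
\end{itemize}
\end{theorem}

Together the two theorems answer (Q2).

\begin{corollary}\label{cor_cloak}
Let $n\geq3$, $1<p,q<\infty$ and $0<R<1$. The class $\CC_{p,q}$ contains a perfect cloak for $B_R$ if and only if \eqref{super} holds. In particular, $\CC_{\infty,\infty}$ contains no perfect cloak.
\end{corollary}

In three dimensions, for example, a perfect isotropic cloak with $\gamma,\gamma^{-1}\in L^p$ exists exactly when $p<2$. The threshold is the one that governs local boundedness of solutions in the work of Bella and Sch\"affner \cite{BS}. We do not characterize the data of smooth or of bounded conductivities. Nor does Theorem \ref{thm_sharp} decide whether a single bounded, uniformly positive $\gamma\neq1$ can satisfy $\Lambda_\gamma=\Lambda_1$.

The proof of Theorem \ref{thm_range} uses thin wires to create nonlocal terms in the energy. This mechanism goes back to Khruslov and is the basis of \cite{CS}, and our first approximation, Lemma \ref{lem_start}, is a simple result of that kind. The main step is to remove the remaining error exactly. We do so by an iteration, loosely modelled on that of Nash \cite{Nash}, whose $j$th step halves the error using polynomially many wires of exponentially small radius. The proof of Theorem \ref{thm_sharp} adapts the determinant argument that Li and Wang \cite{LW} used to count solutions of polynomial growth. It shows that an isotropic medium cannot transmit asymptotically more modes than a homogeneous one, and transmits fewer if it has a region without field.

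\section{Proofs of the main theorems}

All functions are real valued. A function on a sphere centered at the origin is identified with a function on $S$ and is integrated with the surface measure of $S$. Its mean is denoted by a bar.

\subsection{Attaching and removing a collar}
Let $V$ be a spherical shell, or a union of two disjoint shells. In each shell, call one boundary sphere \emph{near} and the other \emph{far}. Let $Q$ be a quadratic functional with values in $[0,\infty]$ on the $H^{1/2}$ functions on the near boundary. For $F$ on the far boundary, set
$$Q^\sharp(F)=\inf\Big\{\int_V|\nabla v|^2+Q(v|_{\rm near}):\ v\in H^1(V),\ v|_{\rm far}=F\Big\}.$$
Let $v_0$ be harmonic in $V$, with value $F$ on the far boundary and zero on the near one. Writing $v=v_0+w$, we get
\begin{equation}\label{collar}
\begin{gathered}
Q^\sharp(F)-\int_V|\nabla v_0|^2=\inf_{w|_{\rm far}=0}\Big\{2\int_V\nabla v_0\cdot\nabla w+\int_V|\nabla w|^2+Q(w)\Big\},\\
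-C\|\p_\nu v_0\|^2_{L^2({\rm near})}\leq Q^\sharp(F)-\int_V|\nabla v_0|^2\leq0.
\end{gathered}
\end{equation}
The second line follows from Green's formula and the trace inequality. The map $F\mapsto\p_\nu v_0|_{\rm near}$ multiplies spherical harmonics of degree $l$ by $O(\varrho^l)$, where $\varrho<1$ depends only on $V$. Therefore
\begin{equation}\label{compact}
|Q_1^\sharp(F)-Q_2^\sharp(F)|\leq C_V\|\varrho^LF\|^2_{L^2}\qquad\text{for all }Q_1,Q_2.
\end{equation}
Recall that a kernel on $S\times S$ is real-analytic if and only if its operator has the form $\varrho^LH\varrho^L$ with $H$ bounded on $L^2$ and $\varrho<1$. Thus the differences in \eqref{compact} have analytic kernels, and these form a precompact set in the uniform norm. In particular, if $Q_k^\sharp\to Q^\sharp$ pointwise, then the kernel of $Q_k^\sharp-Q^\sharp$ tends to zero uniformly.

\begin{lemma}\label{lem_nec}
If $\gamma\in\CC_{1,1}$, then $\Lambda_\gamma\in\RR$. If $(M,g)$ is as in Corollary \ref{cor_manifold}, then $\Lambda_g\in\RR$.
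\end{lemma}

\begin{proof}
In both cases the form is $Q^\sharp$ for a Euclidean collar $V$ with far boundary $S$. So is $L$. By \eqref{compact}, their difference $K$ has an analytic kernel. It is symmetric and $K1=0$.

Let $f_k\geq0$ be an approximate identity at $y\in S$, and write the solution in $V$ as $v_0+w$, as above. The functions $v_0$ converge to the Poisson kernel of $V$ with pole $y$. The functions $w$ depend linearly and continuously on $\p_\nu v_0|_{\rm near}$, so they converge in $H^1(V)$. They are harmonic and vanish on $S$, so they also converge smoothly near $S$. The limit of the solutions is thus a nonnegative, unbounded harmonic function in the connected set $V$, and it vanishes on $S\setminus\{y\}$. Its normal derivative at $x\neq y$ is $K(x,y)-J_0(x,y)$, which is negative by Hopf's lemma.
\end{proof}

Conversely, a thin collar can be removed from any element of $\RR$.

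\begin{lemma}\label{lem_peel}
Let $\Lambda\in\RR$. There are $t_0<1$, $c_0>0$ and forms
$$N_t(f)=\frac12\iint J_t(x,y)(f(x)-f(y))^2,\qquad c_0\leq J_t\leq C|x-y|^{-n},\qquad t_0\leq t\leq1,$$
with symmetric $J_t$, such that $N_1=\Lambda$ and $N_t^\sharp=N_{t'}$ for the shell $t<|x|<t'$ with far boundary $|x|=t'$.
\end{lemma}

\begin{proof}
Write $\Lambda=L+K$ and $K=\varrho^LH\varrho^L$. Put $M=2L+n-2$ and $G_t=(t^{-M}-1)M^{-1}$. As $t\to1$, the operator $\varrho^LG_t$ tends to zero in norm between any two Sobolev spaces. For $t$ near one we may therefore define
$$K_t=t^{-L}K(1-G_tK)^{-1}t^{-L}=(\varrho/t)^LH(1-\varrho^{2L}G_tH)^{-1}(\varrho/t)^L.$$
This operator is symmetric, $K_t1=0$, and its kernel tends uniformly to that of $K$. Hence $N_t=t^{n-2}L+K_t$ has the stated form, with $J_t=t^{n-2}J_0-K_t$.

For smooth $f$, define $u$ in $t_0\leq|x|\leq1$ by
\begin{equation}\label{model}
u(t\,\cdot)=t^L(1-G_tK)f=t^L(f+M^{-1}Kf)-t^{2-n-L}M^{-1}Kf.
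\end{equation}
This function is harmonic, and
$$t^{n-1}\p_tu(t\,\cdot)=t^{n-2}Lu(t\,\cdot)+t^{-L}Kf=N_t\,u(t\,\cdot).$$
Thus $u$ is a critical point of the convex functional that defines $N_t^\sharp$, and Green's formula shows that $N_t^\sharp$ and $N_{t'}$ agree on $u(t'\,\cdot)$. These functions are dense in $H^{1/2}(S)$, because $1-G_{t'}K$ is invertible.
\end{proof}

\subsection{A first approximation}
Until the end of the proof of Theorem \ref{thm_range}, we fix $p$, $q$, $\Lambda$ and $R$ as in that theorem. Choose $a_\infty,b_\infty,\varsigma>0$ so that the radii $a_t=a_\infty+\varsigma/t$ and $b_t=b_\infty-\varsigma/t$ satisfy
$$R<a_\infty<a_1<b_1<b_\infty<1,\qquad t_0\leq b_1.$$
The shells $A_t=\{a_t<|x|<b_t\}$, $t\geq1$, increase with $t$. We write a function on $\p A_t$ as $F=(f,g)$, with $f$ on the outer sphere and $g$ on the inner one. The \emph{energy form} of a conductivity on $\p A_t$ assigns to $F$ the least energy of an extension of $F$ to $A_t$. We call a form $P$ on $\p A_t$ \emph{ideal} if
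$$P(f,g)=N_{b_t}(f)+I(g-\bar f)$$
for some bounded form $I\geq0$ on $H^{1/2}(S)$. A shell with an ideal energy form has the desired response on the outside and passes only the constant $\bar f$ to the inside.

If $P$ is ideal and we attach the collar $A_{t'}\setminus\overline{A_t}$, with far boundary $\p A_{t'}$, then $P^\sharp$ is ideal. Indeed, split a function on the outer collar into its radial part and its part with zero spherical means. The minimization over the latter decouples and gives $N_{b_{t'}}(f)$. What remains is a nonnegative form in $(\bar f,g)$ that is invariant under adding a common constant.

\begin{lemma}\label{lem_start}
For every $\e>0$ there is a smooth positive conductivity, equal to one outside $A_{3/2}$, whose energy form on $\p A_2$ differs from an ideal form by at most $\e\|F\|^2_{L^1}$.
\end{lemma}

\begin{proof}
We use the collar $A_2\setminus\overline{A_1}$. Call a functional $Q$ on $\p A_1$ \emph{attainable} if $Q^\sharp$ is a pointwise limit of energy forms of bounded, uniformly positive conductivities that equal one outside $A_1$. By the remark after \eqref{compact}, such limits hold in the norm used in the lemma. In particular, if $Q_k$ are attainable and $Q_k^\sharp\to Q^\sharp$ pointwise, then $Q$ is attainable. Energy forms also converge under mollification of the conductivity. It therefore suffices to show that the ideal form $(f,g)\mapsto N_{b_1}(f)$ is attainable.

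Consider first finitely many disjoint closed caps $O_i,O_i'$ on the outer sphere and numbers $c_i>0$. Let
\begin{equation}\label{network}
Q(f,g)=\sum_ic_i\,(f|_{O_i}-f|_{O_i'})^2
\end{equation}
if $f$ is constant on each cap, and $Q=\infty$ otherwise. As $n\geq3$, we can join $O_i$ to $O_i'$ by tubes in $A_1$ with disjoint closures. Give the middle third of the $i$th tube a constant conductivity for which its conductance is $c_i$. Give the end thirds conductivity $k$, and the rest of $A_1$ conductivity $\tau$. Let $\tau\downarrow0$ and then $k\uparrow\infty$. The infima converge in the first limit by monotonicity, and in the second by monotonicity and weak lower semicontinuity. Hence $Q$ is attainable.

Next, let $J=\min(J_{b_1},\lambda)$ with $\lambda>0$, and $N(f)=\frac12\iint J\,(f(x)-f(y))^2$. Divide $S$ into $k$ cells, each of which contains, and is contained in, a cap of measure comparable to $1/k$. For each ordered pair of distinct cells $\sigma,\sigma'$, choose a cap $O_{\sigma\sigma'}\subset\sigma$ of measure comparable to $k^{-2}$, so that the doubled caps are disjoint. Let $Q_k$ be the functional \eqref{network} that joins $O_{\sigma\sigma'}$ to $O_{\sigma'\sigma}$ with conductance $\iint_{\sigma\times\sigma'}J$. Let $Q_k'$ be the same sum with averages over the caps in place of values. Then $Q_k'(f)\leq C\lambda\|f\|_{L^2}^2$, and $Q_k'(f)\to N(f)$ for continuous $f$. Consequently $Q_k'(f_k)\to N(f)$ whenever $f_k\to f$ in $L^2$.

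Compactness of the trace now gives $\liminf Q_k^\sharp\geq N^\sharp$. Conversely, a Lipschitz function can be made constant on the caps by a modification on the doubled caps, with bounded Lipschitz constants. The modified functions converge uniformly, hence in $H^{1/2}$. This gives $\limsup Q_k^\sharp\leq N^\sharp$, so $N$ is attainable. Finally, let $\lambda\uparrow\infty$ and use monotonicity and lower semicontinuity again.
\end{proof}

\subsection{The iteration}
By \eqref{super}, we can fix $\alpha>0$ and $\beta\geq0$ with
\begin{equation}\label{exponents}
\alpha p<n-1,\qquad\beta q<n-1,\qquad\alpha+\beta>2.
\end{equation}
When $q=\infty$, the middle condition is replaced by $\beta=0$. For integers $j\geq2$, let
$$\e_j=2^{-j}\e_*,\qquad\delta_j=\delta_*\,\e_j^{1/(n-1-\alpha)}.$$
The order of the choices matters. First we take $\e_*$ small. Then we take $\gamma_2$ from Lemma \ref{lem_start} with $\e=\e_2$. Finally we take $\delta_*\leq1$ small. Constants denoted by $C$ or $c$, and those implied by $O(\cdot)$, are independent of $j$, $\e_*$, $\gamma_2$ and $\delta_*$. Since $j\geq2$, they can be absorbed into a factor $j^C$. Constants denoted by $C_0$ may depend on $\gamma_2$, but not on $j$ or $\delta_*$.

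\begin{proposition}\label{prop_iter}
There are smooth positive conductivities $\gamma_j$ and open sets $Z_j\subset A_{j+1/4}$, $j\geq2$, with the following properties.
\begin{itemize}
\item[(a)] We have $\gamma_j=1$ outside $A_{j-1/2}$. The energy form $E_j$ of $\gamma_j$ on $\p A_j$ satisfies $E_j=P_j+D_j$, where $P_j$ is ideal and $|D_j(F)|\leq\e_j\|F\|_{L^1}^2$.
\item[(b)] Outside $Z_j$ we have $\gamma_{j+1}=(1-\zeta_j)\gamma_j$, where $\zeta_j\geq0$ and $\|\zeta_j\|_{C^1}\leq j^C\e_j$. The distance from $Z_j$ to each $Z_i$, $i<j$, is at least $j^{-C}$.
\item[(c)] The integrals $\int_{Z_j}(1+\gamma_{j+1}^p+\gamma_{j+1}^{-q})$ decay exponentially in $j$. If $q=\infty$, the last term is omitted, and the $\gamma_j$ have a common positive lower bound.
\end{itemize}
\end{proposition}

We take $\e_*$ so small that $\sum\|\zeta_j\|_{C^1}\leq1/2$. Then (b) implies
\begin{equation}\label{background}
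C_0^{-1}\leq\gamma_j\leq C_0,\qquad|\nabla\gamma_j|\leq C_0\qquad\text{outside }\overline{Z_2}\cup\dots\cup\overline{Z_{j-1}}.
\end{equation}

\begin{proof}
Suppose that $\gamma_j$ has been constructed. Write $\e=\e_j$, $\delta=\delta_j$ and $A=A_{j+1}$. Let $F$ be a smooth function on $\p A$ with $\|F\|_{L^1}\leq1$. The construction below does not depend on $F$.

If $\sigma$ is a smooth positive conductivity that equals one outside $A_{j+1/4}$, and $u$ is its solution in $A$ with boundary value $F$, then
\begin{equation}\label{apriori}
\sup_{A_{j+1/2}}|u|+\int_{A_{j+1/2}}\sigma|\nabla u|^2\leq j^C.
\end{equation}
To see this, apply \eqref{collar} to the collar $A\setminus\overline{A_{j+1/4}}$, whose width is comparable to $j^{-2}$, and extend $v_0$ by zero. We get $u=v_0+w$ with
$$\int_A\sigma|\nabla w|^2\leq C\|\p_\nu v_0\|^2_{L^2({\rm near})}\leq j^C.$$
Estimates for harmonic functions bound $v_0$ and $\nabla v_0$ in $A_{j+1/2}$, and $w$ on $\p A_{j+1/2}$, by $j^C$. The maximum principle completes the proof of \eqref{apriori}.

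From now on $u$ is the solution for $\gamma_j$, and $\EE(v)=\int_A\gamma_j|\nabla v|^2$. Forms on $\p A_j$ are applied to functions on $A$ by taking traces.

\smallskip
\emph{Step 1. The form to be added.} The form $D_j$ has a symmetric kernel $k$ on $\p A_j\times\p A_j$ with $|k|\leq2\e$, and it annihilates constants. Let $\eta=6\e/c_0$ and put
$$m=k+3\e+(\eta J_{b_j}-6\e)\,\mathbf 1_{\text{outer}\times\text{outer}},\qquad W(G)=\frac12\iint m(x,y)\,(G(x)-G(y))^2.$$
Then $\e\leq m\leq C\e|x-y|^{-n}$. For $G=(f,g)$ we have
$$\frac12\iint_{\p A_j\times\p A_j}(G(x)-G(y))^2=\iint_{S\times S}(f(x)-f(y))^2+I_*(g-\bar f),$$
where $I_*(\psi)=|S|\int\psi^2+\frac12\iint(\psi(x)-\psi(y))^2$. It follows that
$$W(G)=-D_j(G)+\eta N_{b_j}(f)+3\e I_*(g-\bar f).$$
If $P_j=N_{b_j}(f)+I(g-\bar f)$, then the form
$$P':=E_j-\eta P_j+W=N_{b_j}(f)+\big((1-\eta)I+3\e I_*\big)(g-\bar f)$$
is ideal. We define $P_{j+1}=(P')^\sharp$, an ideal form on $\p A$.

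The difference $B=P'-E_j$ satisfies $|B(G)|\leq C\e(E_j(G)+\|G\|_{L^2}^2)$. For $w\in H^1_0(A)$, this and \eqref{apriori} give $|B(w)|\leq C\e\,\EE(w)$ and $|B(u,w)|\leq j^C\e\,\EE(w)^{1/2}$. Since $P_{j+1}(F)$ is the infimum of $\EE(u)+\EE(w)+B(u+w)$ over such $w$, we obtain
\begin{equation}\label{target}
P_{j+1}(F)=\EE(u)-\eta E_j(u)+W(u)+O(j^C\e^2).
\end{equation}
We will produce the term $-\eta E_j$ by lowering the conductivity, and the term $W$ by wires.

\smallskip
\emph{Step 2. Lowering and discretization.} Let $h=j^{-C_1}$, with $C_1$ large. Choose a smooth $0\leq\chi\leq1$ that equals one on $A_j$, vanishes outside its $h$-neighborhood, and satisfies $|\nabla\chi|\leq C/h$. Put $\zeta_j=\eta\chi$ and $\gamma'=(1-\zeta_j)\gamma_j$. Let $\EE'$ and $u'$ be the energy and the solution for $\gamma'$. The equation for $u'-u$ and \eqref{apriori} give
\begin{equation}\label{uprime}
\EE'(u)-\EE'(u')=\EE'(u-u')\leq j^C\e^2.
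\end{equation}
The function $u$ is harmonic in $A_{j+1/2}\setminus\overline{A_{j-1/2}}$. On the $4h$-neighborhood of $\p A_j$ it therefore has Lipschitz constant at most $j^C$, with $C$ independent of $C_1$. Hence
$$\EE'(u')=\EE(u)-\eta E_j(u)+O\big(j^C(\e h+\e^2)\big).$$

Divide $\p A_j$ into cells of diameter at most $h$ and measure at least $ch^{n-1}$. Number the unordered pairs of cells at distance at least $h$ by $i=1,\dots,N$, and let $c_i$ be the integral of $m$ over the product of the two cells. If $x_i$ and $y_i$ are any points within distance $3h$ of these two cells, then
$$W(u)=\sum_ic_i\,(u(x_i)-u(y_i))^2+O\big(j^C\e h\log(1/h)\big).$$
Indeed, the omitted pairs contribute at most $j^C\e\iint_{|x-y|\leq3h}|x-y|^{2-n}$. On the other pairs, the squared difference changes by at most $j^Ch|x-y|$. Again $C$ is independent of $C_1$. We fix $C_1$ so that the two errors involving $h$ add up to at most $\e/8$. With \eqref{target}, we get
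\begin{equation}\label{discrete}
\Big|P_{j+1}(F)-\EE'(u')-\sum_ic_i\,(u(x_i)-u(y_i))^2\Big|\leq\frac\e8+j^C\e^2.
\end{equation}
Now $N\leq j^C$ and $j^{-C}\e\leq c_i\leq j^C\e$.

\smallskip
\emph{Step 3. The paths of the wires.} Reserve for the index $i$ the two spheres outside $A_j$ at distance $2h+ih/N$ from it. Pick a point in each of the two cells, and move it radially to the adjacent reserved sphere. This defines $x_i$ and $y_i$. If they lie on the same sphere, join them by a shortest great circle arc. Otherwise, follow such an arc from $x_i$ to a direction $\omega_i\in S$, move radially to the other reserved sphere, and follow such an arc to $y_i$.

We choose the directions $\omega_i$ successively. The radial projection of any path to $S$ consists of at most two arcs. As $n\geq3$, its $\theta$-neighborhood has measure at most $C\theta$. Assign the width $\theta_l=l^{-C_2}$ to all paths of generation $l$. For large $C_2$, the corresponding neighborhoods, over all generations, cover at most half of $S$. We may therefore choose $\omega_i$ outside the neighborhoods of all previous paths, and at distance at least $c$ from the directions of $x_i$ and $y_i$. The new radial segment then has distance at least $c\theta_l$ from each previous path of generation $l$. The new arcs are separated from all previous paths by their radii.

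Round off the right angles on a scale much smaller than $\min(\theta_j,h/N)$. We obtain smooth arcs $\Gamma_i$ from $x_i$ to $y_i$ and a number $\rho=\rho_j=j^{-C_3}$, much smaller than $h$ and $\theta_j$, with these properties:
\begin{itemize}
\item the length $\ell_i$ of $\Gamma_i$ lies in $[\rho,C]$;
\item each point at distance less than $2\rho$ from $\Gamma_i$ has a unique nearest point on $\Gamma_i$, so the curvature is at most $1/\rho$;
\item the $\rho$-neighborhoods of the $\Gamma_i$ lie in $A_{j+1/4}$ and are disjoint from each other and from the $\rho_l$-neighborhoods of the arcs of each generation $l<j$.
\end{itemize}
Each $Z_l$ lies within $\rho_l/4$ of the arcs of generation $l$, as will be clear from its definition in Step 7. By \eqref{background}, \eqref{apriori} and interior estimates,
$$|\nabla u'|\leq C_0j^C\qquad\text{within distance }\rho/2\text{ of }\Gamma_i.$$
On the balls of radius $\rho$ about $x_i$ and $y_i$ we have $\gamma'=\gamma_j=1$. Hence $|\nabla u'|\leq j^C$ on the balls of radius $\rho/2$. By \eqref{uprime} and Poincar\'e's inequality in $A\setminus A_j$, we also have $|u-u'|\leq j^C\e$ at $x_i$ and $y_i$. Thus \eqref{discrete} remains true with the differences of $u$ replaced by
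$$\Delta_i=u'(x_i)-u'(y_i),\qquad|\Delta_i|\leq j^C.$$

\smallskip
\emph{Step 4. The wires.} Let $\varpi$ be the volume of the unit ball in $\R^{n-1}$. Define $r_i$ and $\sigma_i$ by
$$\varpi\,r_i^{n-1}=c_i\ell_i,\qquad\sigma_i=(r_i/\delta)^{n-1}.$$
Up to factors $j^{\pm C}$, each $r_i$ equals $r:=\e^{1/(n-1)}$. For small $\e_*$ and $\delta_*$, the ratios $r_i/\rho$ and $\delta/r_i$ are therefore as small as we wish, uniformly in $i$ and $j$. Near $\Gamma_i$, let $d$ be the distance to $\Gamma_i$, let $s$ be the distance to $\{x_i,y_i\}$, and let $t\in[0,\ell_i]$ be the arclength parameter of the nearest point on $\Gamma_i$. Define
$$\hat\gamma=\begin{cases}
\sigma_i&\text{if }d<\delta\text{ or }s<4\delta,\\
\delta^\beta&\text{if }\delta\leq d<2\delta\text{ and }s\geq4\delta,\\
(r_i/s)^{n-1}&\text{if }d\geq2\delta\text{ and }4\delta\leq s<r_i,
\end{cases}$$
and $\hat\gamma=\gamma'$ elsewhere. The three lines describe a conducting core, an insulating coat and two contacts. Let $\hat E$ be the energy form of $\hat\gamma$ on $\p A$. We claim that
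\begin{equation}\label{wire}
\Big|\hat E(F)-\EE'(u')-\sum_ic_i\Delta_i^2\Big|\leq j^C\e\sqrt r+C_0j^C\big(\delta^{n-1}+\delta^{n-3+\beta}\big).
\end{equation}
We will use that a parallel normal frame identifies $\{d<4\delta,\ 0<t<\ell_i\}$ with a straight cylinder, with distortion $1+O(\delta/\rho)$.

\smallskip
\emph{Step 5. The upper bound in \eqref{wire}.} Modify $u'$ in the balls $s<2r_i$ to a function $u''$ that equals $u'(x_i)$ and $u'(y_i)$, respectively, on the two balls $s<r_i$. We can keep the gradient bounded by $j^C$ there, so $\EE'(u'')\leq\EE'(u')+j^Cr^n$. Note that $r^n=\e r$.

Let $U_i(t)$ equal $u'(x_i)$ for $t\leq8\delta$ and $u'(y_i)$ for $t\geq\ell_i-8\delta$, and let it be affine in between. As a competitor, take $U_i(t)$ where $d\leq\delta$ and $u''$ where $d\geq2\delta$, with linear interpolation in $d$. It is constant on the contacts and on the balls $s<4\delta$. Its energy in the $i$th core is
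$$(1+O(\delta/\rho))\,\sigma_i\,\varpi\delta^{n-1}\Delta_i^2/\ell_i=(1+O(\delta/\rho))\,c_i\Delta_i^2.$$
In the coats its gradient is at most $C_0j^C/\delta$, so its energy there is at most $C_0j^C\delta^{n-3+\beta}$. This proves the upper bound.

\smallskip
\emph{Step 6. The lower bound in \eqref{wire}.} Let $v=u'+w$ with $w\in C_c^\infty(A)$. Let $T$ be the union of the tubes $d<2\delta$, and put $X^2=\int_{A\setminus T}\gamma'|\nabla w|^2$. We have
\begin{equation}\label{split}
\int_A\hat\gamma|\nabla v|^2=\int_{A\setminus T}\gamma'|\nabla v|^2+\sum_iY_i,
\end{equation}
where $Y_i$ is the integral near $\Gamma_i$ of the nonnegative function $(\hat\gamma-\gamma'\mathbf 1_{A\setminus T})|\nabla v|^2$.

For $x\in T$ off the arcs, consider the ray that starts at the nearest point of the arc and passes through $x$. Let $x^*$ be the point on it at distance $4\delta-d(x)$ from the arc. Put $\tilde w(x)=w(x^*)$ in $T$, and $\tilde w=w$ elsewhere. Then
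$$|\nabla\tilde w(x)|\leq C\,\frac{\delta}{d(x)}\,|\nabla w(x^*)|,\qquad dx\leq C\Big(\frac{d(x)}\delta\Big)^{n-2}dx^*.$$
Since $n\geq3$, the $L^1$ norm of $\nabla\tilde w$ on any subset of $T$ is at most $C$ times that of $\nabla w$ on the reflected subset. The function $\tilde w$ is bounded and the arcs have codimension at least two, so $\tilde w\in W_0^{1,1}(A)$. It can be used as a test function for the smooth solution $u'$. This gives
$$\Big|\int_{A\setminus T}\gamma'\nabla u'\cdot\nabla w\Big|=\Big|\int_T\gamma'\nabla u'\cdot\nabla\tilde w\Big|\leq C_0j^C\delta^{(n-1)/2}X,$$
and hence
\begin{equation}\label{outside}
\int_{A\setminus T}\gamma'|\nabla v|^2\geq\EE'(u')+\tfrac12X^2-C_0j^C\delta^{n-1}.
\end{equation}
Also, $\gamma'\geq1/2$ within $4\delta$ of $A\setminus A_j$. Integration along radii from $\p A$ yields
\begin{equation}\label{L1}
\|\tilde w\|_{L^1(A\setminus A_j)}\leq C\|\nabla\tilde w\|_{L^1(A\setminus A_j)}\leq CX.
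\end{equation}

At $x_i$, consider the cone of half-angle $\pi/4$ and length $\rho/2$ that points opposite to $\Gamma_i$. In this cone $d=s$. Let $[v]_{x_i}$ be the average of $v$ over the part where $r_i/4<s<r_i/2$, and define $[v]_{y_i}$ in the same way. We compare these two averages in three steps.

First, integrate along the core in the cylinder coordinates. The averages of $v$ over its pieces $\delta<t<2\delta$ and $\ell_i-2\delta<t<\ell_i-\delta$ differ by at most $(1+C\delta/\rho)(Y_i/c_i)^{1/2}$. Second, use the Poincar\'e and trace inequalities in the ball $s<4\delta$. The average over such a piece differs from the average over the section $s=4\delta$ of the cone by at most $C(\delta^{2-n}Y_i/\sigma_i)^{1/2}$. Third, integrate along the rays of the cone, where the weight in $Y_i$ is at least $\frac12(r_i/s)^{n-1}$ for $4\delta<s<r_i/2$. The last average differs from $[v]_{x_i}$ by at most $C(r_i^{2-n}Y_i)^{1/2}$. Since $\delta^{2-n}/\sigma_i\leq r_i^{2-n}\leq Cr_i/(\rho c_i)$, we conclude that
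\begin{equation}\label{series}
Y_i\geq\big(1-C\sqrt{r_i/\rho}\big)\,c_i\,\big([v]_{x_i}-[v]_{y_i}\big)^2.
\end{equation}

Next, $[u']_{x_i}=u'(x_i)+O(j^Cr)$. By integration along the rays, $[w]_{x_i}$ differs by at most $Cr_i^{1-n/2}X$ from the average of $w$ over the part $\rho/4<s<\rho/2$ of the cone. The latter average is $O(j^CX)$ by \eqref{L1}. The same holds at $y_i$, so
$$[v]_{x_i}-[v]_{y_i}=\Delta_i+e_i,\qquad|e_i|\leq j^C(r+r^{1-n/2}X).$$
Using $(\Delta_i+e_i)^2\geq\Delta_i^2-2|\Delta_ie_i|$ in \eqref{series}, we get
$$\sum_iY_i\geq\sum_ic_i\Delta_i^2-j^C\e\sqrt r-j^C\e\,r^{1-n/2}X.$$
The last term is at most $\frac12X^2+j^C\e^2r^{2-n}$, and $\e^2r^{2-n}=\e r$. Together with \eqref{split} and \eqref{outside}, this proves \eqref{wire}.

\smallskip
\emph{Step 7. Conclusion.} Let $\kappa=\min(\alpha,\alpha+\beta-2)>0$. Since $\delta^{n-1-\alpha}\leq\e$, the estimates \eqref{discrete} and \eqref{wire} give
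$$|\hat E(F)-P_{j+1}(F)|\leq\e\Big(\frac18+j^C\e^{1/(2n-2)}+C_0j^C\delta^\kappa\Big).$$
The numbers $\e_j$ and $\delta_j$ decay exponentially. The choice of $\e_*$ therefore makes the second term at most $1/8$ for all $j$, and the later choice of $\delta_*$ does the same for the third.

Let $Z_j$ be the union of the sets $\{d<3\delta\}\cup\{s<2r_i\}$. Approximate $\hat\gamma$ almost everywhere by smooth functions that have the same upper and lower bounds and equal $\gamma'$ outside $Z_j$. Their energy forms converge pointwise, hence in norm by \eqref{compact}. A sufficiently close approximation $\gamma_{j+1}$ satisfies (a) with $\e_{j+1}=\e/2$, and it satisfies (b).

It remains to check (c), for which it is enough to consider $\hat\gamma$. Here the implied constants may depend on $\gamma_2$ and $\delta_*$. We have $1\leq\sigma_i\lesssim j^C\delta^{-\alpha}$. The integral of $(r_i/s)^{(n-1)p}$ over a contact is at most $C(r_i^n+\sigma_i^p\delta^n)\log(1/\delta)$. Hence
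$$\int_{Z_j}(1+\hat\gamma^p+\hat\gamma^{-q})\lesssim j^C\big(\delta^{n-1-\alpha p}+\delta^{n-1-\beta q}+r^n\big),$$
which decays exponentially by \eqref{exponents}. If $q=\infty$, then $\beta=0$, and all the values introduced in Step 4 are at least one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_range}]
One inclusion is Lemma \ref{lem_nec}. For the other, take the sequence from Proposition \ref{prop_iter}. Each point lies in at most one $Z_j$, so $\gamma_j$ converges pointwise to a positive function $\gamma$. On $Z_j$ we have $\gamma_{j+1}/2\leq\gamma\leq\gamma_{j+1}$, and outside all the $Z_j$ we have $\gamma_2/2\leq\gamma\leq\gamma_2$. Also $\gamma=1$ for $|x|\leq a_\infty$ and for $|x|\geq b_\infty$. By (c), $\gamma\in\CC_{p,q}$.

Let $\psi\geq0$ be smooth and supported in $|x|<a_\infty$. Put $\tilde\gamma=\gamma+\psi$ and $\tilde\gamma_j=\gamma_j+\psi$. Fix $f\in C^\infty(S)$, and let $u_j$ be the smooth solution for $\tilde\gamma_j$ in $\Omega$. The number $\Lambda_{\tilde\gamma_j}(f)$ is the minimum of
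$$\int_{\Omega\setminus A_j}(1+\psi)|\nabla v|^2+E_j(v|_{\p A_j}),\qquad v|_S=f.$$
If $E_j$ is replaced by $P_j$, the minimum is $\Lambda(f)$. It is attained by the function \eqref{model} outside the shell and the constant $\bar f$ inside. Both minimizers are bounded uniformly in $j$, so (a) gives $\Lambda_{\tilde\gamma_j}(f)\to\Lambda(f)$.

Outside $\bigcup_{k\geq j}Z_k$, the ratio $\tilde\gamma/\tilde\gamma_j$ tends to one uniformly as $j\to\infty$. On $Z_k$ with $k\geq j$, property (b), \eqref{background} and interior estimates give $\tilde\gamma_j\leq C_0$ and $|\nabla u_j|\leq C_0k^C\|f\|_{L^\infty}$. Moreover, $\sum_kk^C\int_{Z_k}(1+\gamma+\gamma^{-1})<\infty$ by (c). With $H_j=\tilde\gamma_j\nabla u_j$, it follows that
$$\int_\Omega\tilde\gamma|\nabla u_j|^2\to\Lambda(f),\qquad\int_\Omega\tilde\gamma^{-1}|H_j|^2\to\Lambda(f).$$
The first limit shows that $\Lambda_{\tilde\gamma}(f)\leq\Lambda(f)$, with smooth competitors. The field $H_j$ is smooth and divergence free. So for any $v\in W^{1,1}(\Omega)$ with trace $f$,
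$$\int_\Omega\tilde\gamma|\nabla v|^2\geq2\int_\Omega H_j\cdot\nabla v-\int_\Omega\tilde\gamma^{-1}|H_j|^2=2\Lambda_{\tilde\gamma_j}(f)-\int_\Omega\tilde\gamma^{-1}|H_j|^2\longrightarrow\Lambda(f).$$
Thus $\Lambda_{\gamma+\psi}=\Lambda$ for every such $\psi$, first on smooth functions and then on $H^{1/2}(S)$ by continuity. In particular, $\Lambda_\gamma=\Lambda$.

Take $\psi>0$ on $B_R$, and let $v$ be the minimizer for $\gamma+\psi$. Then
$$\Lambda(f)=\int\gamma|\nabla v|^2+\int\psi|\nabla v|^2\geq\Lambda(f)+\int\psi|\nabla v|^2.$$
Hence $v=u_f$, and this function is constant on $B_R$. A bounded, uniformly positive change of conductivity in $B_R$ affects neither the space of finite energy functions, nor the weak equation for $u_f$, nor its energy. This proves the last assertion.
\end{proof}

Corollary \ref{cor_manifold} follows from Theorem \ref{thm_range} and Lemma \ref{lem_nec}.

\subsection{Sharpness}
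From here on, $d=n-1$ and $\T=(\R/2\pi\mathbb Z)^d$, and $p,q$ are as in Theorem \ref{thm_sharp}. After decreasing $p$, we may assume that
$$\frac1p+\frac1q=\frac2d,\qquad1<p,q<\infty.$$
Let $\kappa_1^2\leq\kappa_2^2\leq\dots$ be the positive eigenvalues of $-\Delta$ on $\T$, with orthonormal eigenfunctions $\phi_k$.

We need an upper Weyl bound for rough weights. The covering argument in its proof is that of Birman, Solomyak and Rozenblum, see \cite{BiS}. Isotropy enters through the fact that the same weight appears on both sides of the eigenvalue inequality.

\begin{lemma}\label{lem_weyl}
Let $\gamma>0$ on $\T$, with $\gamma\in L^p$ and $\gamma^{-1}\in L^q$, and let $Z\subset\T$ be measurable. Let $\NN(\lambda)$ be the largest dimension of a space of bounded functions $v\in W^{1,1}(\T)$ such that $\nabla v=0$ almost everywhere on $Z$ and $\int\gamma|\nabla v|^2\leq\lambda\int\gamma v^2$. Then
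$$\limsup_{\lambda\to\infty}\lambda^{-d/2}\NN(\lambda)\leq(2\pi)^{-d}\varpi\,|\T\setminus Z|.$$
\end{lemma}

\begin{proof}
For a cube $Q$, define $\NN_Q$ in the same way, with no boundary condition. Put $W=\gamma^p+\gamma^{-q}$. The Sobolev conjugate of $2q/(q+1)$ is $2p'$, where $p'=p/(p-1)$. On a box $Q'$ of bounded eccentricity, the H\"older and Sobolev inequalities therefore give
\begin{equation}\label{sobolev}
\int_{Q'}\gamma v^2\leq C\Big(\int_{Q'}W\Big)^{2/d}\int_{Q'}\gamma|\nabla v|^2\qquad\text{if }\int_{Q'}v=0.
\end{equation}
We claim that
\begin{equation}\label{count}
\NN_Q(\lambda)\leq1+C\lambda^{d/2}\int_QW.
\end{equation}
Let $c$ be small. If $\int_QW\leq c\lambda^{-d/2}$, apply \eqref{sobolev} to $Q$. Otherwise, for each $x\in Q$, intersect $Q$ with a cube centered at $x$ so that the resulting box $Q'$ satisfies $\int_{Q'}W=c\lambda^{-d/2}$. Besicovitch's theorem gives a subcover of bounded overlap, which has at most $C\lambda^{d/2}\int_QW$ members. By \eqref{sobolev}, a nonzero $v$ with mean zero on each member satisfies $\int\gamma|\nabla v|^2>\lambda\int\gamma v^2$. This proves \eqref{count}.

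Fix $\mu>0$. Divide $\T$ into equal cubes of side $h$, where $h^2\lambda\leq\mu$ and $h^2\lambda\to\mu$ as $\lambda\to\infty$. Let $n_h(x)=\NN_Q(\mu h^{-2})$ for the cube $Q$ containing $x$. Neumann bracketing gives $h^d\NN(\lambda)\leq\int_\T n_h$. By \eqref{count}, the functions $n_h$ are uniformly integrable.

For almost every $x$, the functions $\gamma/\gamma(x)$ on these cubes, rescaled to the unit cube, give weights $\gamma_h$ with $\gamma_h\to1$ in $L^p$ and $\gamma_h^{-1}\to1$ in $L^q$. Suppose that $\int\gamma_hv_h^2=1$ and $\int\gamma_h|\nabla v_h|^2\leq\mu$. Then $v_h$ is bounded in $W^{1,2q/(q+1)}$ and in $L^{2p'}$. Along a subsequence, $v_h\to v$ in $L^2$, and $\int|\gamma_h-1|v_h^2\to0$. Since $\gamma_h^{-1/2}\to1$ in $L^2$, we also have $\gamma_h^{1/2}\nabla v_h\rightharpoonup\nabla v$ in $L^2$.

Applying this to orthonormal families, we find that $\limsup n_h(x)\leq\nu(\mu)$, where $\nu(\mu)$ counts the Neumann eigenvalues of the unit cube in $[0,\mu]$. If $x$ is also a density point of $Z$, then all the limits $v$ are constant, and $\limsup n_h(x)\leq1$. Consequently
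$$\limsup_{\lambda\to\infty}\lambda^{-d/2}\NN(\lambda)\leq\mu^{-d/2}\big(\nu(\mu)\,|\T\setminus Z|+|Z|\big).$$
Finally, $\mu^{-d/2}\nu(\mu)\to(2\pi)^{-d}\varpi$ as $\mu\to\infty$.
\end{proof}

We regard $\Omega$ as a subset of $\T\times\R$, with coordinates $(x',t)$, and extend $\gamma\in\CC_{p,q}$ by one. For a measurable set $Z\subset\Omega$, let $\theta(t)<1$ be the fraction of the slice $\T\times\{t\}$ that lies in $Z$. The next lemma is the adaptation of \cite{LW}.

\begin{lemma}\label{lem_growth}
Let $t_1<t_2$. For a sequence of integers $m\to\infty$, let $V_m$ be an $m$-dimensional space of bounded $W^{1,1}$ functions of finite energy on $\T\times(t_1,t_2)$, whose gradients vanish almost everywhere on $Z$. Let $U_t$, $t_1\leq t\leq t_2$, be positive definite quadratic forms on $V_m$ that are absolutely continuous in $t$ and satisfy
\begin{equation}\label{flux}
U_t(v)=\int_{\T\times\{t\}}\gamma\,v\,\p_tv,\qquad\frac{d}{dt}U_t(v)=\int_{\T\times\{t\}}\gamma|\nabla v|^2
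\end{equation}
for almost every $t$. Then
$$\liminf_{m\to\infty}\frac{\log\det U_{t_2}-\log\det U_{t_1}}{2(\kappa_1+\dots+\kappa_m)}\geq\int_{t_1}^{t_2}(1-\theta(t))^{-1/d}\,dt.$$
\end{lemma}

\begin{proof}
Fix $t$ outside a suitable null set, and let $\|\cdot\|$ be the norm of $L^2(\gamma\,dx')$ on the slice. Choose a basis $v_1,\dots,v_m$ that is orthonormal for $U_t$ and orthogonal for this norm. By \eqref{flux}, $1\leq\|v_k\|\,\|\p_tv_k\|$. Hence
$$\frac d{dt}\log\det U_t=\sum_k\big(\|\p_tv_k\|^2+\|\nabla'v_k\|^2\big)\geq2\sum_k\frac{\|\nabla'v_k\|}{\|v_k\|}.$$
The quotients are the square roots of the diagonal entries of the form $\|\nabla'v\|^2$ in an orthonormal basis. By concavity of the square root, their sum is at least $\sum_k\sqrt{\mu_k}$, where $\mu_1\leq\dots\leq\mu_m$ are the eigenvalues of that form. We have $k\leq\NN(\mu_k)$, with $\NN$ the counting function of the slice. Lemma \ref{lem_weyl} and Weyl's law on $\T$ give
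$$\sqrt{\mu_k}\geq(1-o(1))\,(1-\theta(t))^{-1/d}\,\kappa_k\qquad\text{as }k\to\infty,$$
where the error does not depend on $m$ or $V_m$. The claim follows from Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
(i) Let $h$ belong to the span of the harmonic functions $e^{\kappa_kt}\phi_k(x')$, $k\leq m$. Define $v=h$ outside $\Omega$ and $v=u_{h|_S}$ in $\Omega$. These functions form an $m$-dimensional space $V_m$. Put
$$U_t(v)=\int_{\T\times(-\infty,t)}\gamma|\nabla v|^2.$$
For smooth $\chi=\chi(t)$, the function $\chi v$ has finite energy in $\Omega$, because $v$ is bounded there. The weak equation and $\Lambda_\gamma=\Lambda_1$ give
$$\int_\Omega\gamma\nabla v\cdot\nabla(\chi v)=\pair{\Lambda_\gamma h,\chi h}=\int_\Omega\nabla h\cdot\nabla(\chi h).$$
Thus $\int_{\T\times\R}\gamma\nabla v\cdot\nabla(\chi v)=0$ whenever $\chi$ is constant near $-\infty$ and zero near $+\infty$. This proves the first identity in \eqref{flux}, and the second is clear.

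At $t=\pm1$, the matrix of $U_t$ is the same as for $\gamma=1$. It is diagonal with entries $\kappa_ke^{\pm2\kappa_k}$. So $U_t$ is positive definite for $t\geq-1$, and the quotient in Lemma \ref{lem_growth} for the interval $[-1,1]$ equals $2$. We obtain
$$2\geq\int_{-1}^1(1-\theta(t))^{-1/d}\,dt.$$
Hence $\theta=0$ almost everywhere, and $|Z|=0$.

(ii) Let $K$ multiply spherical harmonics of degree $l\geq1$ by $\tau(-\varrho)^l$, and let $K1=0$. For each $\varrho\in(0,1)$, we have $L+K\in\RR$ if $\tau>0$ is small. Suppose that $L+K=\Lambda_\gamma$ with $\gamma\in\CC_{p,q}$. Below, $c_n$ and $C_n$ are positive constants that depend only on $n$, while $C$ may depend on $\gamma$.

Let $X_m$ be spanned by the first $3m$ Dirichlet eigenfunctions of the cap $S\cap\{t>3/4\}$, extended by zero. On $X_m$ we have $\|f\|_{H^1}\leq C_nm^{1/d}\|f\|_{L^2}$. Put
$$U_t(f)=\int_{\Omega\cap(\T\times(-\infty,t))}\gamma|\nabla u_f|^2.$$
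For $t\leq1/2$, extend $u_f$ by zero outside $\Omega$. Testing the equation with $\chi(t)u_f$ gives \eqref{flux} in this range. Let $\lambda_m$ be the $m$th largest eigenvalue of $U_{-1/2}$ on $X_m$, relative to the norm of $L^2(S)$. If $\lambda_m>0$, then on the span of the top $m$ eigenvectors,
$$\lambda_m\|f\|_{L^2}^2\leq U_{-1/2}(f)\leq U_{1/2}(f)\leq\Lambda_\gamma(f)\leq Cm^{1/d}\|f\|_{L^2}^2.$$
Lemma \ref{lem_growth}, with $Z=\emptyset$, then gives $m\log(Cm^{1/d}/\lambda_m)\geq c_nm^{1+1/d}$ for large $m$. In all cases, therefore,
\begin{equation}\label{small}
U_{-1/2}(f)\leq e^{-c_nm^{1/d}}\|f\|_{L^2}^2
\end{equation}
on a subspace of $X_m$ of codimension less than $m$, once $m$ is large. The same is true for the conductivity one.

Choose $f\in X_m$ in both subspaces, with $\bar f=0$ and $\|f\|_{L^2}=1$. The function $f^*(x)=f(-x)$ has an extension with $H^1(\Omega)$ norm at most $Cm^{1/d}$ that is supported where $t<-1/2$ and $\gamma=1$. Pairing this extension with the two solutions and using \eqref{small}, we get
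$$|\pair{Kf,f^*}|\leq Cm^{1/d}e^{-c_nm^{1/d}/2}.$$
On the other hand, Jensen's inequality gives
$$\pair{Kf,f^*}=\tau\pair{\varrho^Lf,f}\geq\tau\varrho^{\pair{Lf,f}}\geq\tau\varrho^{C_nm^{1/d}}.$$
If $\varrho$ is close enough to one, depending only on $n$, these bounds are incompatible as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cloak}]
If \eqref{super} holds, apply Theorem \ref{thm_range} with $\Lambda=L$. Conversely, let $\gamma\in\CC_{p,q}$ be a perfect cloak. For $k=1,2$, let $\gamma^{(k)}$ equal $k$ in $B_R$ and $\gamma$ elsewhere. If $u$ is the minimizer for $\gamma^{(2)}$ with boundary value $f$, then
$$\Lambda_1(f)=\int_\Omega\gamma^{(1)}|\nabla u|^2+\int_{B_R}|\nabla u|^2\geq\Lambda_1(f)+\int_{B_R}|\nabla u|^2.$$
So $\nabla u=0$ in $B_R$ for every $f$. By Theorem \ref{thm_sharp}(i), this is possible only if \eqref{super} holds.
\end{proof}

\end{document}
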